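\documentclass[12pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\Cay}{\mathrm{Cay}}

\begin{document}

\title{High-Multiplicity Cayley Graphs from Orbits of Induced Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The multiplicity of the second eigenvalue of a graph governs the size of systems of equiangular lines, and symmetry is the usual means of making it large. An irreducible representation of a group of order $n$ has degree at most $\sqrt n$, however, and this has been regarded as a barrier. The best published Cayley graphs of bounded degree, due to Haiman, Schildkraut, Zhang and Zhao, reach multiplicity $n^{2/5}-1$.

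Here we show that Cayley graphs are not subject to the square-root barrier. We work with a whole orbit of representations, similar to those in the frame constructions of Thill and Hassibi, and force all its members to share one eigenvalue. For every prime power $q$, we obtain infinitely many $(q+1)$-regular Ramanujan Cayley graphs whose second eigenvalue is exactly $2\sqrt q$ and has multiplicity at least $c\,n^{2/3}/\log n$. This result is unconditional and includes cubic graphs. Finally, we construct closed hyperbolic surfaces of genus $g$ on which the Laplace eigenvalue $1/4$ has multiplicity at least $g^{2/3-o(1)}$. It is their first positive eigenvalue if Selberg's conjecture holds.
\end{abstract}

\section{Introduction:\\ Second Eigenvalues and Their Multiplicity}

Let $X$ be a connected graph on $n$ vertices, and list the eigenvalues of its adjacency matrix as $\lambda_1>\lambda_2\ge\dots\ge\lambda_n$. The \textit{second eigenvalue multiplicity} $m(X)$ is the number of times $\lambda_2$ occurs in this list. A $(q+1)$-regular graph is \textit{Ramanujan} if each eigenvalue other than $\pm(q+1)$ has absolute value at most $2\sqrt q$.

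Complete graphs have $m(X)=n-1$. Nothing comparable can happen when the degree is bounded, and this fact was the main step in determining the number of equiangular lines with a fixed angle in high dimensions:

\begin{theorem}
A connected graph $X$ with $n$ vertices and maximum degree $\Delta$ satisfies $m(X)=O_\Delta(n/\log\log n)$.
\end{theorem}

\begin{IEEEproof}
See Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}. For regular graphs, the bound is improved to $n/(\log n)^{1/5-o(1)}$ in \cite{MRS}.
\end{IEEEproof}

The authors of \cite{JTYZZ} asked how large $m(X)$ can be at bounded degree, and raised the question separately for Cayley graphs. That case is our subject. Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} improved the exponent for Cayley graphs from $1/3$ to $2/5$. They identified $\sqrt n$ as an apparent barrier for methods based on group representations, and asked for constructions that pass it.

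Our main result, Theorem \ref{thm:main}, gives Cayley graphs of fixed degree with
\begin{align}
m(X)\ge c\,\frac{n^{2/3}}{\log n}.
\end{align}
This settles whether bounded-degree Cayley graphs can exceed $\sqrt n$. We do not determine their optimal exponent, which we place between $2/3$ and $1$.

Section \ref{sec:fourier} reviews the group Fourier matrix and the origin of the barrier. Section \ref{sec:orbit} shows how one eigenvalue can spread along an orbit of representations. Section \ref{sec:quat} builds Cayley graphs with $\lambda_2\le2\sqrt q$, and Section \ref{sec:char} selects a representation with a large orbit that meets this bound exactly. We combine these ingredients in Section \ref{sec:main} and carry the method over to hyperbolic surfaces in Section \ref{sec:surfaces}.

\section{Cayley Graphs and the Group Fourier Matrix}
\label{sec:fourier}

Let $\Gamma$ be a group of order $n$, and let $S=S^{-1}$ be a subset not containing the identity. The Cayley graph $\Cay(\Gamma,S)$ has adjacency operator
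\begin{align}
(\mathbf{A}f)(x)=\sum_{s\in S}f(sx),\qquad f:\Gamma\to\C. \label{eqn:adj}
\end{align}
Its components are the right cosets of $\langle S\rangle$, and each is isomorphic to $\Cay(\langle S\rangle,S)$. Right translations commute with $\mathbf{A}$, so every eigenspace is a representation of $\Gamma$.

The group Fourier matrix puts $\mathbf{A}$ in block-diagonal form. An irreducible representation $\rho$ of degree $d_\rho$ contributes $d_\rho$ copies of the block $\sum_{s\in S}\rho(s)$, so each eigenvalue of that block has multiplicity at least $d_\rho$. For example, all nontrivial irreducible representations of $PSL_2(\F_Q)$ have degree of order $n^{1/3}$. By arranging for $\lambda_2$ to come from a larger block, one can do better:

\begin{theorem}[\cite{HSZZ}]
There are infinitely many connected $18$-regular Cayley graphs $X$ with $m(X)\ge n^{2/5}-1$.
\end{theorem}

\begin{IEEEproof}
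This is proved in \cite[Section 2]{HSZZ}, using one representation of $SL_2(\F_Q)\ltimes\F_Q^2$.
\end{IEEEproof}

Since $\sum_\rho d_\rho^2=n$, the degree of a single representation never accounts for more than $\sqrt n$. We will instead make $\lambda_2$ occur in the blocks of many inequivalent representations.

\section{Sharing an Eigenvalue Along an Orbit of Representations}
\label{sec:orbit}

Thill and Hassibi \cite{TH} build frames by selecting the blocks of the group Fourier matrix that lie in one orbit under a group of automorphisms. The symmetry of the selection forces many inner products to coincide. For special linear groups, their orbit consists of the representations induced from the powers $\psi^a$ of one character of the diagonal subgroup, with $a$ running over a group of units. A similar orbit appears here, where it forces eigenvalues to coincide.

For a character $\psi$ of $\F_Q^\times$, let $\rho_\psi$ be the representation of $PGL_2(\F_Q)$ induced from the character
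\begin{align}
\begin{bmatrix}x&*\\0&y\end{bmatrix}\mapsto\psi(x/y)
\end{align}
of the upper triangular subgroup. It has degree $Q+1$ and is irreducible when $\psi^2\ne1$. Moreover, $\rho_\psi\cong\rho_{\psi'}$ exactly when $\psi'=\psi^{\pm1}$ \cite[Section 4.1]{Bump}.

Automorphisms of $\Gamma$ cannot produce a long orbit with a common spectrum, since at most $|S|!$ of them preserve a generating set $S$. We therefore realize $\psi\mapsto\psi^a$ by an automorphism of $\C$, which fixes the adjacency matrix for every $S$. Below, $\varphi$ denotes Euler's function.

\begin{lemma}
\label{lem:orbit}
Let $\Gamma=B\times PGL_2(\F_Q)$ with $B$ finite, and let $\lambda$ be an eigenvalue of $\Cay(\Gamma,S)$ with $\lambda^2\in\Z$. Suppose that its eigenspace, as a representation of $PGL_2(\F_Q)$, contains $\rho_\psi$ for a character $\psi$ of order $M>2$. Then $\lambda$ has multiplicity at least $(Q+1)\varphi(M)/4$.
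\end{lemma}

\begin{IEEEproof}
The automorphisms of $\C$ fixing $\lambda$ act on the $M$-th roots of unity through a subgroup $J\le(\Z/M\Z)^\times$. Its index is at most $[\Q(\lambda):\Q]\le2$. Let $\tau$ be such an automorphism, acting as $a\in J$.

The map $f\mapsto\tau\circ f$ commutes with (\ref{eqn:adj}) and with right translations. It thus preserves the $\lambda$-eigenspace, and sends a copy of $\rho_\psi$ to a subrepresentation with character $\tau\circ\mathrm{Tr}\,\rho_\psi$. By the formula for an induced character, this equals $\mathrm{Tr}\,\rho_{\psi^a}$. The eigenspace therefore contains at least $|J|/2$ inequivalent irreducible representations of degree $Q+1$.
\end{IEEEproof}

With $B$ fixed and $\varphi(M)$ close to $Q$, the lemma gives multiplicity close to $Q^2$ on about $Q^3$ vertices. The difficulty is that we need an eigenvalue of small algebraic degree which is also the second largest. In a Ramanujan graph, the number $2\sqrt q$ has both properties as soon as it occurs at all.

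\section{Cayley Graphs from Quaternion Algebras}
\label{sec:quat}

\subsection{Tools from Automorphic Forms}

Let $F$ be a global field with adele ring $\A_F$. Let $E/F$ be a separable quadratic extension with conjugation $\sigma$ and associated quadratic character $\eta$ of $\A_F^\times/F^\times$. By a \textit{Hecke character} of $E$ we always mean a continuous character of $\A_E^\times/E^\times$ of finite order. For a place $w$ of $F$, we write $\chi_w$ for the restriction of $\chi$ to $(E\otimes F_w)^\times$.

For unitary characters $\mu_1,\mu_2$ of $F_w^\times$, let $I(\mu_1,\mu_2)$ be the normalized principal series of $GL_2(F_w)$. It is irreducible and determines the unordered pair $\{\mu_1,\mu_2\}$. Suppose that $w$ is nonarchimedean, with ring of integers $O_w$ and uniformizer $\varpi$. We need three standard facts \cite[Chapter 4]{Bump}:
\begin{itemize}
\item[(P1)] The restriction of $I(\mu_1,\mu_2)$ to $GL_2(O_w)$ depends only on the restrictions of the $\mu_i$ to $O_w^\times$.
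\item[(P2)] If both $\mu_i$ are trivial on $1+\varpi^aO_w$, $a\ge1$, then the vectors fixed by $1+\varpi^aM_2(O_w)$ form the representation of $GL_2(O_w/\varpi^a)$ induced from the character $\mu_1\otimes\mu_2$ of the upper triangular subgroup. Its degree is $|\mathbb{P}^1(O_w/\varpi^a)|$.
\item[(P3)] If the residue field has $q$ elements, the Hecke operator of $\mathrm{diag}(\varpi,1)$ acts on the $GL_2(O_w)$-fixed vector of $I(1,1)$ by $2\sqrt q$.
\end{itemize}

The deeper results that we use are collected in the next theorem.

\begin{theorem}
\label{thm:tools}
Let $D$ be a quaternion division algebra over $F$.
\begin{itemize}
\item[(a)] A Hecke character $\chi\ne\chi^\sigma$ of $E$ gives a cuspidal automorphic representation $\pi(\chi)$ of $GL_2(\A_F)$, with central character $\eta\cdot\chi|_{\A_F^\times}$. Its component at $w$ depends only on $\chi_w$. If $w$ splits into $w',w''$, this component is $I(\chi_{w'},\chi_{w''})$. At a nonsplit nonarchimedean place it is supercuspidal if $\chi_w\ne\chi_w^\sigma$, and unramified if $E/F$ and $\chi$ are unramified there.
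\item[(b)] The infinite-dimensional automorphic representations of $D^\times(\A_F)$ correspond bijectively to the cuspidal representations of $GL_2(\A_F)$ that are essentially square-integrable wherever $D$ ramifies. The correspondence is given place by place, preserves central characters, and is the identity wherever $D$ splits. The remaining automorphic representations are characters of the reduced norm.
\item[(c)] Suppose $F$ is a function field. If a cuspidal representation of $PGL_2(\A_F)$ is unramified at a place with residue field $\F_q$, its Hecke eigenvalue there has absolute value at most $2\sqrt q$.
\item[(d)] Characters of finite order, prescribed at finitely many places of $E$, are the local components of some Hecke character.
\end{itemize}
\end{theorem}

\begin{IEEEproof}
Part (a) is the dihedral construction of Hecke and Maass \cite{Maass}, in the form of \cite[Sections 4 and 12]{JL}. Part (b) is the Jacquet--Langlands correspondence \cite[Sections 14--16]{JL}, with complete proofs in \cite{GJ} for number fields and \cite{BR} for function fields. Part (c) is Drinfeld's theorem \cite{Drinfeld}. Part (d) is the Grunwald--Wang theorem with no condition on the order \cite[Chapter X, Theorem 5]{AT}.
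\end{IEEEproof}

Our algebras will ramify only at nonarchimedean places. Call $\chi$ \textit{admissible} if every place $w$ where $D$ ramifies is nonsplit in $E$ and has $\chi_w\ne\chi_w^\sigma$. Then $\pi(\chi)$ corresponds to an automorphic representation of $D^\times(\A_F)$, which we denote by $\pi_\chi$. The following lemma lets us vary $\chi$ without disturbing the ramified places.

\begin{lemma}
\label{lem:twist}
Let $\chi_0$ be admissible, and let $\Sigma$ be the set of nonarchimedean places of $F$ where $D$, $E$ or $\chi_0$ ramifies. Let $\xi$ be a Hecke character of $E$ that is unramified above $\Sigma$, and put $\chi=\chi_0\,\xi/\xi^\sigma$. Then $\chi$ is admissible, and $\pi_\chi$ has the same central character as $\pi_{\chi_0}$. At $w\in\Sigma$, their local components are isomorphic if $w$ is nonsplit, and have isomorphic restrictions to $GL_2(O_w)$ if $w$ is split.
\end{lemma}

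\begin{IEEEproof}
The character $\xi/\xi^\sigma$ is trivial on $\A_F^\times$. At a nonsplit $w\in\Sigma$, the character $\xi_w$ depends only on the valuation, so $\xi_w=\xi_w^\sigma$ and $\chi_w=\chi_{0,w}$. At a split place, apply (P1).
\end{IEEEproof}

\subsection{Building the Graphs}
\label{sec:graphs}

Fix a prime power $q$. Until the end of Section \ref{sec:main}, our data are as follows:
\begin{itemize}
\item $E=\F_q(z)$ and $F=\F_q(u)$, where $u=z+z^{-1}$ and $\sigma(z)=z^{-1}$.
\item $v$ is the pole of $u$. It splits in $E$ into the zero $\pp$ and the pole $\bar\pp$ of $z$.
\item $w_1$ is the place $u=2$. It ramifies in $E$.
\item $w_2$ is the place $u=\zeta+\zeta^{-1}$, where $\zeta\in\F_{q^2}$ has order $q+1$. It has degree one, and it is inert in $E$ because $\zeta\notin\F_q$.
\item $D$ is the quaternion algebra over $F$ ramified exactly at $w_1$ and $w_2$, and $G$ is the algebraic group $D^\times$ modulo its center.
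\end{itemize}

Up to a change of variable, this is the algebra behind Morgenstern's Ramanujan graphs \cite{Morgenstern}, the function field version of those of Lubotzky, Phillips and Sarnak \cite{LPS}. The next two lemmas follow that construction. We include proofs because we need additional congruence conditions at $w_1$ and $w_2$.

The functions in $F$ that are regular away from $w_2$ form a polynomial ring $R$ over $\F_q$. Let $\OO$ be a maximal $R$-order in $D$, and identify $\OO_w$ with $M_2(O_w)$ for $w\ne w_1,w_2$. Let $\mathfrak{P}$ be the maximal ideal of $\OO_{w_1}$. Define a compact open subgroup $K^1=\prod_wK^1_w$ of $G(\A_F)$ by taking $K^1_{w_1}$ to be the image of $1+\mathfrak{P}$, $K^1_{w_2}=G(F_{w_2})$, and $K^1_w=PGL_2(O_w)$ otherwise.

\begin{lemma}
\label{lem:classone}
We have $G(\A_F)=G(F)K^1$ and $G(F)\cap K^1=1$.
\end{lemma}

\begin{IEEEproof}
The \textit{mass} of a compact open subgroup $K$ is the sum of $|G(F)\cap gKg^{-1}|^{-1}$ over the double cosets $G(F)gK$. Passing to a subgroup multiplies the mass by the index.

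Let $K'$ be obtained from $K^1$ by using the image of $\OO_{w_1}^\times$ at $w_1$. As $R$ is a principal ideal domain, the double cosets of $K'$ are the ideal classes of $\OO$. Their stabilizers are the finite groups $\OO_g^\times/\F_q^\times$, where $\OO_g$ is the corresponding maximal order. The Eichler mass formula over $R$ \cite{DVG} gives mass $(q^\delta-1)/(q^2-1)$ when the discriminant is a prime of degree $\delta$. Here $\delta=1$ and $[K':K^1]=|\F_{q^2}^\times/\F_q^\times|=q+1$, so $K^1$ has mass $1$.

An element of a stabilizer for $K^1$ is represented by some $x\in\OO_g^\times$ lying in $\F_q^\times(1+\mathfrak{P})$. After scaling, $x\in1+\mathfrak{P}$. This is a pro-$p$ group, where $p$ is the characteristic, and $x$ has finite order. Thus $(x-1)^{p^j}=x^{p^j}-1=0$ for some $j$, and so $x=1$ since $D$ is a division algebra. All stabilizers are trivial, and mass $1$ means that there is a single double coset.
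\end{IEEEproof}

Write $K_v^1\,\mathrm{diag}(\varpi_v,1)\,K_v^1$ as a disjoint union of cosets $h_iK_v^1$, $0\le i\le q$. The Hecke operator at $v$ is $(Tf)(g)=\sum_if(gh_i)$. By Lemma \ref{lem:classone}, there are unique factorizations
\begin{align}
h_i=\gamma_ik_i,\qquad\gamma_i\in G(F),\quad k_i\in K^1. \label{eqn:gens}
\end{align}
The $\gamma_i$ are distinct and nontrivial because the cosets $h_iK_v^1$ are. The component of $k_i$ at each $w\ne v$ is $\gamma_i^{-1}$.

\begin{lemma}
\label{lem:cayley}
Let $K=\prod_wK_w$ be an open normal subgroup of $K^1$ with $K_v=K_v^1$. Suppose that the images of $k_0,\dots,k_q$ in $\Gamma=K^1/K$ are distinct and nontrivial, and let $S$ be the set of these images. Then $S=S^{-1}$, and $T$, acting on functions on $G(F)\backslash G(\A_F)/K$, is the adjacency operator of $\Cay(\Gamma,S)$. This graph is Ramanujan, and it has no more components than $\Gamma$ has characters of degree one.
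\end{lemma}

\begin{IEEEproof}
Lemma \ref{lem:classone} identifies the double coset space with $\Gamma$, compatibly with right translation by $K^1$. Each element of $\Gamma$ has a representative $k$ with trivial component at $v$. For such $k$,
\begin{align}
f(kh_i)=f(h_ik)=f(\gamma_ik_ik)=f(k_ik).
\end{align}
So $T$ has the form (\ref{eqn:adj}). It is self-adjoint, since its defining double coset in $PGL_2(F_v)$ is closed under inversion. Hence $S=S^{-1}$.

Now decompose the functions according to automorphic representations of $G(\A_F)$. By Theorem \ref{thm:tools}(b,c), those of infinite dimension give eigenvalues of absolute value at most $2\sqrt q<q+1$. The others are characters of the reduced norm with square $1$, and each gives one eigenvalue $\pm(q+1)$. Distinct such characters restrict to distinct characters of $\Gamma$. This bounds the multiplicity of $q+1$, which is the number of components.
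\end{IEEEproof}

\section{Choosing the Character}
\label{sec:char}

By (P3), the representation $\pi_\chi$ has Hecke eigenvalue $2\sqrt q$ at $v$ whenever $\chi_v=1$. We take $\chi=\chi_0\,\xi/\xi^\sigma$ as in Lemma \ref{lem:twist}. The fixed factor $\chi_0$ makes $\chi$ admissible, and the varying factor $\xi$ supplies the long orbit.

\subsection{The Fixed Factor}

\begin{lemma}
\label{lem:chi0}
There is an admissible Hecke character $\chi_0$ of $E$ with $\chi_0|_{\A_F^\times}=\eta$ and $\chi_{0,v}=1$.
\end{lemma}

\begin{IEEEproof}
The group $\A_F^\times/F^\times$ is a closed subgroup of $\A_E^\times/E^\times$, so $\eta$ extends to a unitary character $\chi_1$ of the latter. The quotient is profinite and $\chi_1^2$ factors through it, so $\chi_1$ has finite order.

Use Theorem \ref{thm:tools}(d) to choose a Hecke character $\beta$ with the following components. Put $\beta_\pp=\chi_{1,\pp}^{-1}$ and $\beta_{\bar\pp}=1$. For $w\in\{w_1,w_2\}$, put $\beta_w=1$ if $\chi_{1,w}\ne\chi_{1,w}^\sigma$. Otherwise choose $\beta_w$ with $(\beta_w/\beta_w^\sigma)^2\ne1$. This is possible because $(z/\sigma(z))^2=z^4\ne1$, and characters of finite order separate the points of $E_w^\times$.

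Set $\chi_0=\chi_1\beta/\beta^\sigma$. It restricts to $\eta$, and it is admissible because
\begin{align}
\chi_0/\chi_0^\sigma=(\chi_1/\chi_1^\sigma)(\beta/\beta^\sigma)^2.
\end{align}
Finally, $\chi_{0,\pp}=1$ by construction, and $\chi_{0,\pp}\chi_{0,\bar\pp}=\eta_v=1$.
\end{IEEEproof}

\subsection{The Varying Factor}

We will take $\xi$ to be a Dirichlet character of $\F_q[z]$ that is trivial on $z$. For it to have large order, $z$ must have small order modulo the conductor. This is the classical device by which a unit of small order gives a quadratic order with a large class number.

Fix a prime $\ell$ dividing $q^2+q+1$, so that $\ell$ is odd and prime to $q$. For $t\ge1$, define the following:
\begin{itemize}
\item $\theta\in\overline{\F}_q$ is an element of order $L=\ell^t$.
\item $\F_Q=\F_q(\theta)$, so $Q=q^e$, where $e$ is the order of $q$ modulo $L$.
\item $\NN$ is the place $z=\theta$ of $E$, and $\nn$ is the place of $F$ below it.
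\item $\psi$ is a character of the cyclic group $\F_Q^\times$ with kernel exactly $\F_q^\times\langle\theta\rangle$, and $M$ is its order.
\end{itemize}

\begin{lemma}
\label{lem:arith}
The integer $e$ is odd and tends to infinity with $t$. Moreover, $\varphi(M)\ge c_1Q/\log Q$, where $c_1>0$ depends only on $q$.
\end{lemma}

\begin{IEEEproof}
This elementary estimate is deferred to Appendix \ref{sec:appendix}.
\end{IEEEproof}

Since $e$ is odd and $L>2$, no power of $q$ is $-1$ modulo $L$. So $\theta^{-1}$ is not conjugate to $\theta$ over $\F_q$, which means that $\sigma(\NN)\ne\NN$. Thus $\nn$ splits in $E$ and has residue field $\F_Q$.

\begin{lemma}
\label{lem:xi}
There is a Hecke character $\xi$ of $E$ that is unramified away from $\NN$, is given by $\psi$ on the units at $\NN$, and satisfies $\xi_\pp=\xi_{\bar\pp}=1$.
\end{lemma}

\begin{IEEEproof}
Let $W$ be the group of ideles that are units at every place other than $\bar\pp$. Since $\F_q[z]$ is a principal ideal domain, $\A_E^\times=E^\times W$ and $E^\times\cap W=\F_q^\times$. As $\psi$ is trivial on $\F_q^\times$, we may define
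\begin{align}
\xi(yx)=\psi(x_\NN\bmod\NN),\qquad y\in E^\times,\quad x\in W. \label{eqn:xi}
\end{align}
Only the claim at $\pp$ remains. The uniformizer $z$ is a unit away from $\pp$ and $\bar\pp$, so $1=\xi(z)=\xi_\pp(z)\psi(\theta)=\xi_\pp(z)$. Since $\xi_\pp$ is unramified, it is trivial.
\end{IEEEproof}

\section{Meeting the Ramanujan Bound with High Multiplicity}
\label{sec:main}

We now have everything needed for our main result.

\begin{theorem}
\label{thm:main}
For every prime power $q$, there are a constant $c>0$ and infinitely many connected, simple, $(q+1)$-regular Ramanujan Cayley graphs $X$ such that
\begin{align}
\lambda_2=2\sqrt q\qquad\text{and}\qquad m(X)\ge c\,\frac{n^{2/3}}{\log n},
\end{align}
where $n$ is the number of vertices. In particular, this holds for cubic Cayley graphs.
\end{theorem}

\begin{IEEEproof}
Take $\chi_0$ from Lemma \ref{lem:chi0} and $\Sigma$ from Lemma \ref{lem:twist}, noting that $v\notin\Sigma$. The central character of $\pi_{\chi_0}$ is $\eta^2=1$, so it is a representation of $G(\A_F)$. For each $w\in\Sigma$, choose an open normal subgroup $K_w$ of $K_w^1$ that fixes a nonzero vector in the local component of $\pi_{\chi_0}$. Put
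\begin{align}
B=\prod_{w\in\Sigma}K_w^1/K_w .
\end{align}
These choices do not depend on $t$.

For all but finitely many places $w$, the elements $\gamma_i$ in (\ref{eqn:gens}) have distinct nontrivial reductions modulo $w$. The degree $e$ of $\nn$ tends to infinity. So for large $t$, the place $\nn$ has this property and lies outside $\Sigma\cup\{v\}$. Let $K_\nn$ be the kernel of $PGL_2(O_\nn)\to PGL_2(\F_Q)$, and let $K_w=K_w^1$ at all remaining places. Lemma \ref{lem:cayley} gives a simple $(q+1)$-regular Ramanujan graph $\Cay(\Gamma,S)$ with
\begin{align}
\Gamma=B\times PGL_2(\F_Q).
\end{align}

Take $\xi$ from Lemma \ref{lem:xi} and put $\chi=\chi_0\,\xi/\xi^\sigma$. By Lemma \ref{lem:twist}, $\pi_\chi$ is an automorphic representation of $G(\A_F)$. We check its $K_w$-fixed vectors at each place:
\begin{itemize}
\item At $w\in\Sigma$, there is a nonzero fixed vector by Lemma \ref{lem:twist}.
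\item At $v$, the component is $I(1,1)$. By (P3), $T$ acts on its fixed vector by $2\sqrt q$.
\item At $\nn$, the component is $I(\mu,\mu^{-1})$, where $\mu$ is given by $\psi$ on units. By (P2), the fixed vectors form $\rho_\psi$.
\item At every other place, the component is unramified.
\end{itemize}
The $2\sqrt q$-eigenspace of $\Cay(\Gamma,S)$ therefore contains $\rho_\psi$. By Lemmas \ref{lem:orbit} and \ref{lem:arith}, for large $t$ its dimension is at least
\begin{align}
\frac{(Q+1)\varphi(M)}{4}\ge\frac{c_1Q^2}{4\log Q}. \label{eqn:total}
\end{align}

For $Q>3$, the group $\Gamma$ has at most $2|B|$ characters of degree one. The graph thus has at most $2|B|$ components, all isomorphic to $X=\Cay(\langle S\rangle,S)$. The graph $X$ is connected and Ramanujan, and has $2\sqrt q$ as an eigenvalue. Hence $\lambda_2=2\sqrt q$. Dividing (\ref{eqn:total}) and $|\Gamma|$ by the number of components gives
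\begin{align}
m(X)\ge\frac{c_1Q^2}{8|B|\log Q},\qquad\frac{Q(Q^2-1)}2\le n\le|B|Q^3 .
\end{align}
Since $B$ is fixed and $Q\to\infty$, the theorem follows.
\end{IEEEproof}

Table \ref{table:compare} compares this with the earlier constructions.

\begin{table}[ht]
\caption{Second Eigenvalue Multiplicity of Bounded-Degree Cayley Graphs}
\label{table:compare}
\centering
\begin{tabular}{l l c}
\hline\hline
Group & Source of the multiplicity & Order of the lower bound\\
\hline
$PSL_2(\F_Q)$ \cite{JTYZZ} & one representation & $n^{1/3}$\\
$SL_2(\F_Q)\ltimes\F_Q^2$ \cite{HSZZ} & one representation & $n^{2/5}$\\
Subgroup of $B\times PGL_2(\F_Q)$ & one orbit of representations & $n^{2/3}/\log n$\\
\hline
\end{tabular}
\end{table}

\section{Hyperbolic Surfaces from Real Quadratic Fields}
\label{sec:surfaces}

A similar barrier arises for the first positive Laplace eigenvalue of a closed hyperbolic surface of genus $g$. The constructions of \cite{BC} and \cite{CCV} give multiplicity of order $\sqrt g$. Fortier Bourque, Gruda-Mediavilla, Petri and Pineault \cite{FGPP} ask whether this order can be exceeded. They point out that an approach through regular covers would have to force several large irreducible representations into the first eigenspace together.

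Our method applies with $1/4$ in the role of $2\sqrt q$. That dihedral forms can have eigenvalue $1/4$ goes back to Maass \cite{Maass}, and counting such forms by class numbers is familiar from weight one \cite{Duke}. The counterpart of Theorem \ref{thm:tools}(c) is Selberg's conjecture \cite{Selberg} that weight-zero Maass cusp forms for congruence subgroups of $SL_2(\Z)$ have eigenvalue at least $1/4$. The last sentence of the next theorem is conditional on it. The rest is unconditional.

\begin{theorem}
\label{thm:surfaces}
There is a sequence of closed, connected, orientable hyperbolic surfaces of genus $g\to\infty$ that have no Laplace eigenvalue in $(0,975/4096)$, and on which $1/4$ has multiplicity at least $g^{2/3-o(1)}$. If Selberg's conjecture holds, then $1/4$ is their first positive eigenvalue.
\end{theorem}

\begin{IEEEproof}
Take $F=\Q$, $E=\Q(\sqrt5)$ and $\epsilon=(1+\sqrt5)/2$. Let $D$ be ramified exactly at $2$ and $3$, both inert in $E$, and fix a maximal order $\OO$. By Theorem \ref{thm:tools}(d), there is an admissible $\chi_0$ that is trivial at both real places. Let $\Sigma$ be as in Lemma \ref{lem:twist}. For $p\in\Sigma$, choose an open subgroup $K_p\le\OO_p^\times$ that fixes a nonzero vector in the local component of $\pi_{\chi_0}$. We take $K_2$ inside the torsion-free group $1+4\OO_2$.

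For a large prime $r$, let $N=\epsilon^r-\epsilon^{-r}$ be the $r$-th Lucas number. Then $\epsilon^{2r}\equiv1\pmod N$ and $r=O(\log N)$. As $\epsilon^2-1=\epsilon$ is a unit, $\epsilon^2$ has order exactly $r$ modulo every prime ideal dividing $N$. Hence each prime $p\mid N$ exceeds $\sqrt r$ and lies outside $\Sigma$. Also, $N^2+4$ is five times a square, so each such $p$ splits in $E$. We may therefore write $(N)=\NN\,\sigma(\NN)$, with coprime factors and $O_E/\NN\cong\Z/N\Z$.

Let $\Psi$ be the group of characters of $(O_E/\NN)^\times$ that are trivial on $-1$ and $\epsilon$. It has at least $\varphi(N)/(4r)$ elements. The field $E$ has class number one and unit group $\pm\epsilon^{\Z}$. So, just as in (\ref{eqn:xi}), each $\psi\in\Psi$ defines a Hecke character $\xi$ that is trivial at the real places, unramified away from $\NN$, and given by $\psi$ on the units at $\NN$. Put $\chi=\chi_0\,\xi/\xi^\sigma$. We use all of these characters, so every orbit in $\Psi$ contributes.

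If $p^a$ exactly divides $N$, with $a\ge1$, let $K_p=\Z_p^\times(1+p^aM_2(\Z_p))$. At the remaining primes outside $\Sigma$, let $K_p=GL_2(\Z_p)$. Put $K=\prod_pK_p$ and
\begin{align}
Y=D^\times\backslash D^\times(\A_\Q)/\R^\times SO(2)K .
\end{align}
This is a finite union of closed orientable hyperbolic surfaces, the choice of $K_2$ having removed torsion. By strong approximation, its components are indexed by $\widehat\Z^\times/\mathrm{Nrd}(K)$ \cite[Chapters 28 and 38]{Voight}. There are thus $O(2^\omega)$ components, where $\omega$ is the number of primes dividing $N$. Dropping the conditions at $N$ exhibits $Y$ as a cover, of degree at most $|PGL_2(\Z/N\Z)|\le N^3$, of a fixed union of surfaces. Each component therefore has genus $O(N^3)$.

The central character of $\pi_\chi$ is unramified at $N$. By (P2) and Lemma \ref{lem:twist}, the $K$-fixed vectors in the finite part of $\pi_\chi$ form a space of dimension at least $|\mathbb{P}^1(\Z/N\Z)|\ge N$. The real component is $I(1,1)$, whose spherical vector has Laplace eigenvalue $1/4$ \cite[Chapter 2]{Bump}. The component at $p\mid N$ determines the $p$-part of $\psi$ up to inversion, so at most $2^\omega$ characters $\psi$ give the same representation. The multiplicity of $1/4$ on $Y$ is therefore at least
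\begin{align}
\frac{N\varphi(N)}{4r\,2^\omega}=N^{2-o(1)},
\end{align}
where we used $2^\omega=N^{o(1)}$ and $\varphi(N)=N^{1-o(1)}$. Some component, of genus $g=O(N^3)$, then has multiplicity at least $N^{2-o(1)}\ge g^{2/3-o(1)}$. Its genus tends to infinity, since a closed hyperbolic surface has at most $2g-2$ eigenvalues in $[0,1/4]$ \cite{OR}.

Finally, Theorem \ref{thm:tools}(b) shows that each positive eigenvalue on $Y$ is that of a weight-zero Maass cusp form for a congruence subgroup. It is at least $975/4096$ by the theorem of Kim and Sarnak \cite{KS}, and at least $1/4$ under Selberg's conjecture.
\end{IEEEproof}

\section{Conclusion}

We have shown that the second eigenvalue of a Cayley graph of bounded degree can have multiplicity of order at least $n^{2/3}/\log n$, even when the graph is cubic and Ramanujan. One dihedral form places an eigenvalue at the edge of the Ramanujan interval, and that eigenvalue is then shared by an orbit of induced representations whose size has order at least $n^{1/3}/\log n$.

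Two questions are left unanswered. The first is whether Cayley graphs of bounded degree can reach multiplicity $n^{1-o(1)}$. The second is whether the conclusion about the first eigenvalue in Theorem \ref{thm:surfaces} can be obtained without Selberg's conjecture. For this, it would suffice to exclude eigenvalues in $(0,1/4)$ on infinitely many of the surfaces constructed there.

\appendices

\section{The Size of the Orbit: Proof of Lemma \ref{lem:arith}}
\label{sec:appendix}

Since $q^3\equiv1\pmod\ell$, we have $q^{3\ell^{t-1}}\equiv1\pmod{\ell^t}$. Thus $e$ divides $3\ell^{t-1}$ and is odd. As $\ell$ is odd, the power of $\ell$ in $q^{3e}-1$ equals the power of $\ell$ in $(q^3-1)e$. Since $L$ divides $q^{3e}-1$, this gives $L\le(q^3-1)e$. Hence $e\to\infty$, and
\begin{align}
M\ge\frac{Q-1}{(q-1)L}\ge\frac{Q-1}{q^4\log_qQ}. \label{eqn:M}
\end{align}

It remains to bound $\varphi(M)/M$ from below. For $j\ge0$, let $P_j$ be the set of primes $r\mid M$ for which $\ell^j$ is the exact power of $\ell$ in the order of $q$ modulo $r$. Since $M\mid Q-1$, that order divides $e$, and so it divides $3\ell^j$. Every prime in $P_j$ therefore divides $q^{3\ell^j}-1$, which gives $|P_j|\le3\ell^j\log_2q$. These primes are all congruent to $1$ modulo $\ell^j$, so the $i$-th smallest exceeds $i\ell^j$. It follows that
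\begin{align}
\sum_{r\mid M}\frac1r\le\sum_{j\ge0}\frac{1+\log(3\ell^j\log_2q)}{\ell^j}=:C<\infty,
\end{align}
where the first sum is over primes and $C$ does not depend on $t$. Therefore
\begin{align}
\frac{\varphi(M)}M=\prod_{r\mid M}\left(1-\frac1r\right)\ge\exp(-2C).
\end{align}
Together with (\ref{eqn:M}), this proves the lemma. \hfill$\blacksquare$

\end{document}
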